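\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{defin}{Definition}
\newtheorem{theor}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}
\newcommand{\C}{\mathbf C}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\M}{\mathcal M}
\newcommand{\Cyl}{\mathcal C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\fin}{\hfill$\triangleleft$\medskip}

\begin{document}

\title{General Solution of Functional Equations Defined by\\
Arbitrary Birational Mappings $F:\C^N\to\C^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study birational functional equations (BFEs)
$$y(w+1)=F(w,y(w)),\qquad w\in\C,\quad y\in\C^N,$$
where $F$ is birational in $y$ and its coefficients are constants or arbitrary
meromorphic functions of $w$. Rerikh found the general solution when the
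coefficients are constant and $F$ is birationally equivalent to a
linear-fractional map. For every $F$, in every degree and dimension, we
construct a single meromorphic map $Y(w,c)$ on $\C\times\C^N$ with two
properties. Substituting $N$ periodic holomorphic functions for $c$ gives
solutions. Every nonsingular meromorphic solution arises in this way in each
horizontal strip of finite width. If the iterates of a constant $F$ have
unbounded degrees, $Y$ cannot be rational in $c$.
\end{abstract}

\section{Introduction. Statement of the Problem.}

Let $\M$ be the field of meromorphic functions of $w\in\C$. The subject of this
paper is the system
\begin{equation}\label{bfe}
y(w+1)=F(w,y(w)),\qquad F=(F_1,\dots,F_N),\quad F_i\in\M(y_1,\dots,y_N),
\end{equation}
where $F$ is birational over $\M$, that is, it has an inverse of the same form.
All Cremona transformations with constant coefficients are allowed. So is any
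scalar equation of order $N$ in which $y(w+N)$ is rational in the lower shifts
and is a nondegenerate linear-fractional function of $y(w)$. Examples are the
H\'enon recurrences and the difference Painlev\'e equation
$$y(w+1)+y(w)+y(w-1)=\frac{a_1w+a_2}{y(w)}+a_3 .$$
The problem is to find one expression $Y(w,I(w))$, containing $N$ arbitrary
functions $I=(I_1,\dots,I_N)$ of period $1$, which describes the meromorphic
solutions of (\ref{bfe}).

Rerikh \cite{Re} wrote such an expression explicitly for linear-fractional maps
with constant coefficients and for their birational conjugates. He observed that
the iterates of all these maps have bounded degree. Praagman \cite{Pr} proved
that every invertible linear system over $\M$ has a meromorphic fundamental
matrix, which settles degree one for variable coefficients. In higher degree,
meromorphic solutions are known for scalar first-order equations with constant
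coefficients \cite{Sh1,Ya} or with coefficients satisfying growth conditions
\cite{HKLM}, and for certain difference Painlev\'e equations \cite{Sh2}. We know
of no earlier theorem giving even one nonsingular meromorphic solution of every
BFE.

If $F$ is an automorphism of $\C^N$ or of a smooth projective rational variety,
solutions can be obtained as sections of a fibre bundle over $\C/\mathbf Z$.
Oka theory applies to this bundle \cite{Gr,Fo,ADGWX}. A general birational map,
however, is not an automorphism of any projective model \cite{DF}. We replace the
bundle by a non-Hausdorff manifold and prove the required approximation theorem
for it directly. This solves the problem, strip by strip, for all $F$ and all $N$.

\section{Main Result}

Every element of $\M(y)$ can be written as $P/Q$, where $P,Q$ are polynomials in
$y$ with entire coefficients whose zero sets in $\C\times\C^N$ have no common
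component. Indeed, take $P,Q$ coprime over $\M$ and multiply both by a function of
$w$ so that all the coefficients become entire without a common zero. The polar
set is then $\{Q=0\}$. Over a bounded disc in the $w$-plane \emph{the orders of the
poles are bounded}: only finitely many components have the form
$\{w={\rm const}\}$, and the others have multiplicity at most $\deg Q$.

Call a birational map over $\M$ \emph{regular} at $(w,y)\in\C\times\C^N$ if it is
holomorphic there and its Jacobian in $y$ does not vanish. By the above, its set
of regular points is $\{q\ne0\}$ for some polynomial $q(w,y)$ in $y$ with entire
coefficients. The same holds with any plane domain in place of $\C$.

\begin{defin}{\rm
Let $S_R=\{|\im w|<R\}$, $0<R\le\infty$. A \emph{nonsingular solution} of
(\ref{bfe}) in $S_R$ is an $N$-tuple $y$ of meromorphic functions in $S_R$ such
that $F$ is regular at $(w,y(w))$ for some $w$ (hence for all $w$ outside a
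discrete set) and (\ref{bfe}) holds identically. \emph{Periodic} means of period $1$.
}\end{defin}

\begin{theor}\label{main}{\rm
For every BFE (\ref{bfe}) there are an $N$-tuple $Y(w,c)$ of meromorphic functions
on $\C\times\C^N$ and a proper analytic subset $\Sigma\subset\C\times\C^N$,
containing their poles, such that
$$Y(w+1,c)=F(w,Y(w,c)),\qquad \det(\partial Y/\partial c)\not\equiv0,$$
and the following statements hold.

(a) Let $R\le\infty$ and let $I:S_R\to\C^N$ be a periodic holomorphic map whose
graph is not contained in $\Sigma$. Then
\begin{equation}\label{gs}
y(w)=Y(w,I(w))
\end{equation}
is a nonsingular solution in $S_R$.

(b) Let $y$ be any nonsingular solution in $S_{R'}$, $R'\le\infty$. Then for every
$R<R'$ it has the form (\ref{gs}) in $S_R$, with $I$ as in (a).
}\end{theor}

\noindent Proof. Besides Cartan's Theorems A and B we use the following classical
facts (see \cite{Fo,Ho}).
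\begin{itemize}
\item[(F1)] A Stein submanifold of a Hausdorff complex manifold has a Stein
neighbourhood \cite{Si}.
\item[(F2)] A topologically trivial holomorphic vector bundle on a Stein manifold
is holomorphically trivial.
\item[(F3)] Let $E$ be a holomorphically convex compact set in a Stein manifold. A
section of a coherent sheaf near $E$ can be approximated uniformly on $E$ by global
sections.
\item[(F4)] For such $E$ there is a smooth strictly plurisubharmonic exhaustion
function, negative on $E$ and positive outside a given neighbourhood of $E$.
\item[(F5)] On a bounded strongly pseudoconvex domain in $\C^m$ with smooth
boundary, the $\dbar$-equation for bounded smooth closed $(0,1)$-forms has a
linear solution operator that is bounded in the sup norms \cite{Ke}.
\end{itemize}

\paragraph{Step 1. The suspension of $F$.}
Regard $\Phi(w,y)=(w+1,F(w,y))$ as a bimeromorphic self-map of $\C\times\CP^N$.
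Write $p\sim p'$ if, for some $k\in\mathbf Z$, the map $\Phi^k$ is biholomorphic
near $p$ and sends $p$ to $p'$. This is an equivalence relation. Let
$$\kappa:\C\times\CP^N\to Z$$
be the quotient map. It is open, and it is injective on $D\times\CP^N$ for each
disc $D$ of diameter less than $1$. All discs in the $w$-plane will be that small,
and we identify them with their images in the cylinder $\Cyl=\C/\mathbf Z\cong\C^*$.
Thus $Z$ is a second countable complex manifold, in general not Hausdorff, and $w$
induces a submersion $\pi:Z\to\Cyl$.

The set $\pi^{-1}(D)$ is covered by the \emph{charts}
$$\kappa\bigl((D+k)\times\{z_i\neq0\}\bigr)\cong D\times\C^N,\qquad
k\in\mathbf Z,\quad 1\le i\le N+1,$$
where the $z_i$ are homogeneous coordinates. The transition between two charts is
birational over $\M$, and their intersection is exactly its set of regular points.
Hence \emph{the complement of a chart in $\pi^{-1}(D)$ is an analytic hypersurface}.

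Put $X_n=\Cyl\times\C^n$, with points $x=(w,c)$. A \emph{section} on an open subset
of $X_n$ is a holomorphic map $f$ to $Z$ with $\pi f(w,c)=w$. Its graph consists of
the points $(f(w,c),c)\in Z\times\C^n$. To \emph{approximate} $f$ on a compact set
$E$ means to find sections whose graphs over $E$ lie in any prescribed neighbourhood
of the graph of $f|_E$. A \emph{homotopy} near $E$ is a continuous family of sections
on one neighbourhood of $E$. A \emph{tube} around $f$ near $E$ is a section $T(x,u)$,
defined for $x$ near $E$ and $u\in\C^N$, $|u|<2$, such that $T(x,0)=f(x)$ and
$(x,u)\mapsto(T(x,u),c)$ is biholomorphic onto an open subset of $Z\times\C^n$.

\begin{lemma}\label{tube}{\rm
Let $E\subset X_n$ be a compact set with a basis of Stein neighbourhoods. Let $f$ be a
section near $E$ such that $f^*\ker d\pi$ is topologically trivial. Then there is a
tube around $f$ near $E$.
}\end{lemma}

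\noindent Proof. Let $M=Z\times\C^n$, and let $H\subset M\times M$ be the set of pairs
of distinct points without disjoint neighbourhoods. It is closed, since it is the
closure of the diagonal minus the union of the squares of all Hausdorff open sets.
Let $G$ be the graph of $f$ over a compact neighbourhood of $E$. Distinct points of
$G$ are separated by the projection to $X_n$, so $G\times G$ misses $H$. By
compactness, $W\times W$ misses $H$ for some open $W\supset G$. This $W$ is Hausdorff.

By (F1), the graph over a small Stein neighbourhood of $E$ has a Stein neighbourhood in
$W$. By (F2) and Theorem B, there are $N$ vertical holomorphic vector fields on it that
form a frame along the graph. Compose their flows for small times $u_1,\dots,u_N$,
apply the inverse function theorem, and rescale $u$. \fin

Every section to which we apply this lemma is homotopic to one defined on a set with
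the homotopy type of a point or a circle. The triviality hypothesis therefore always holds.

\paragraph{Step 2. Approximation over a disc.}
We first extend the translations of one chart to the other charts.

\begin{lemma}\label{spray}{\rm
Let $Z'$ be a finite union of charts over a disc $D$, and let $U$ be one of them. There
are a holomorphic vector bundle $L_U\to Z'$ and a holomorphic map $\sigma_U:L_U\to Z'$
preserving $w$ such that $\sigma_U(z,0)=z$ for all $z$, and for $z\in U$ the derivative
of $\sigma_U(z,\cdot)$ at $0$ maps onto $\ker d\pi_z$.
}\end{lemma}

\noindent Proof. Let $\Delta=Z'\setminus U$, a reduced divisor. Put
$L_U=\mathcal O(-m\Delta)^{\oplus N}$, and let $\iota:L_U\to\C^N$ be induced by the
inclusion $\mathcal O(-m\Delta)\subset\mathcal O$. For $z\in U$ set
$\sigma_U(z,\xi)=z+\iota(\xi)$ in the coordinates of $U$. For $z\in\Delta$ set
$\sigma_U(z,\xi)=z$. We show that for large $m$ this map is holomorphic at the points
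over $\Delta$.

Let $U'\subset Z'$ be another of the charts, with coordinates $(w,v)$. Let $g(w,v)$ be
the transition to $U$, and let $h$ be a local reduced equation of $\Delta$. Write the
components of $g^{-1}$ as $P_j/Q_j$ as above, so that $Q_j(w,g)\ne0$ off $\Delta$.
The expressions
$$\frac{P_j(w,g+\xi)}{Q_j(w,g)}=v_j+\sum_{\alpha\ne0}p_{j\alpha}\xi^\alpha,\qquad
\frac{Q_j(w,g+\xi)}{Q_j(w,g)}=1+\sum_{\alpha\ne0}q_{j\alpha}\xi^\alpha$$
are polynomials in $\xi$. Their coefficients lie in $\M(v)$ and have poles only on
$\Delta$, of bounded order. Choose $m$ so that these orders are at most $m-2$ for all
the finitely many charts $U'$. For $\xi=h^mt$, $t\in\C^N$, the point
$v'=g^{-1}(w,g+\xi)$ is given by
$$v_j'=\frac{v_j+h^2A_j}{1+h^2B_j},$$
with $A_j,B_j$ holomorphic in $(w,v,t)$. Near $\{h=0\}\times\C^N$, therefore, $v'$ is
holomorphic, $v'=v+O(h^2)$, and $h(w,v')=h(w,v)(1+O(h))$. If $h(w,v)=0$, then $v'=v$.
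If $h(w,v)\neq0$, then $(w,v')\in U\cap U'$ and its coordinates in $U$ are $g+\xi$. In
both cases $\sigma_U$ equals the point $(w,v')$ of $U'$. \fin

\begin{lemma}\label{local}{\rm
Let $C\subset B\subset D\times\C^n$ be compact, with $B$ convex and $C$ polynomially
convex. Let $\Lambda$ be the product of $D$ with a linear subspace of $\C^n$. Let $f_t$,
$0\le t\le1$, be a homotopy near $C$ that is independent of $t$ on $\Lambda$, and
suppose that $f_0$ is a section near $B$. Then $f_1$ can be approximated on $C$ by
sections near $B$ that equal $f_0$ on $\Lambda$.
}\end{lemma}

\noindent Proof. Choose a finite union of charts $Z'$ containing $f_0(B)$ and all
$f_t(C)$. Call a section near $C$ \emph{good} if it can be approximated on $C$ by
sections near $B$ that take values in $Z'$ and equal $f_0$ on $\Lambda$. The set of
$t$ for which $f_t$ is good is closed and contains $0$. We show that it is open.

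Let $\varphi=f_t$ be good. By Lemma \ref{tube}, its graph over $C$ has a Stein
neighbourhood $W\subset Z'\times\C^n$. By Theorem A there are sections $e_1,\dots,e_l$
of bundles $L_{U_1},\dots,L_{U_l}$ over $W$ such that the velocities at $\lambda=0$ of the
moves $z\mapsto\sigma_{U_j}(z,\lambda e_j(z))$ span $\ker d\pi$ along this graph. Compose
the $l$ moves, starting from $\varphi(x)$. By Theorem B, the derivative in
$(\lambda_1,\dots,\lambda_l)$ at $0$ has a holomorphic right inverse near $C$. By the
inverse function theorem, each $f_{t'}$ with $t'$ close to $t$ is then the last term of a chain
$$\varphi_0=\varphi,\qquad
\varphi_j=\sigma_{U_j}\bigl(\varphi_{j-1},\,\lambda_j(x)\,e_j(\varphi_{j-1})\bigr),
\quad 1\le j\le l,$$
where the $\lambda_j$ are small holomorphic functions near $C$ vanishing on $\Lambda$.

Suppose that $\varphi_{j-1}$ is good, and let $f$ be a close approximant near $B$. Then
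$\lambda_je_j(f)$ is a section of $f^*L_{U_j}$ near $C$ vanishing on $\Lambda$. By (F3)
it can be approximated on $C$ by a section $\xi$ near $B$ vanishing on $\Lambda$. The
section $\sigma_{U_j}(f,\xi)$ approximates $\varphi_j$, so $\varphi_j$ is good. By
induction, $f_{t'}$ is good. \fin

\paragraph{Step 3. Approximation over the cylinder.}
Let $K_R=\{w\in\Cyl:|\im w|\le R\}$. A \emph{block} is the product of some $K_R$ with a
closed ball in $\C^N$.

\begin{lemma}\label{global}{\rm
Let $B$ be a block and let $E\subset B$ be compact and holomorphically convex in $X_N$.
Let $f_t$ be a homotopy near $E$ such that $f_0$ is a section near $B$. Then $f_1$ can be
approximated on $E$ by sections near $B$ that are homotopic to $f_0$ near $B$.
}\end{lemma}

\noindent Proof. As before, it suffices to prove that the set of $t$ for which $f_t$ can
be so approximated is open. Take such a $t$ and a tube $T$ around $f_t$ near $E$. Let
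$g$ be an approximant near $B$, and let $t'$ be close to $t$. Near $E$ we can write
$g=T(x,a(x))$ and $f_{t'}=T(x,b(x))$ with $|a|,|b|<1/2$. Then
$$G(x,\tau)=T\bigl(x,a(x)+\tau(b(x)-a(x))\bigr)$$
is a section near $E\times\{|\tau|\le1\}$ with $G(\cdot,0)=g$ and $G(\cdot,1)=f_{t'}$.
It is enough to approximate $G$ by sections near $B\times\{|\tau|\le1\}$ that still
equal $g$ at $\tau=0$.

Let $X'\supset B$ be a product of an open annulus and an open ball on which $g$ is
defined. By (F4), $X'$ has a strictly plurisubharmonic exhaustion $\rho$ such that
$\rho<0$ on $E$ and $G$ is defined near $\{\rho\le0\}\times\{|\tau|\le1\}$. Add to
$\rho$ a small positive multiple of $(\im w)^2$, which preserves these properties.
Let $B\subset\{\rho\le s_*\}$. Choose smooth functions $\chi_1,\dots,\chi_l\ge0$ of $w$,
supported in small discs, whose sum is $1$ on the projection of $\{\rho\le s_*+1\}$.
Because of the added term, for small $\varepsilon>0$ all the functions
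$$\rho_j=\rho-\varepsilon(\chi_1+\dots+\chi_j),\qquad 0\le j\le l,$$
are strictly plurisubharmonic exhaustions of $X'$. Moreover,
$\{\rho_l\le s\}\supset\{\rho\le s+\varepsilon\}$ for $s\le s_*$. So we reach $B$ in
finitely many steps of the following kind: \emph{given a section $G$ near
$\{\rho_{j-1}\le s\}\times\{|\tau|\le1\}$ with $G(\cdot,0)=g$, approximate it by such a
section near $\{\rho_j\le s\}\times\{|\tau|\le1\}$.}

For one step, take discs ${\rm supp}\,\chi_j\subset D''\Subset D'\Subset D$ in the
annulus of $X'$, and a tube $\Theta(x,\tau,u)$ around $G$. Choose a regular value $s'>s$
of $\rho_j$ and a number $r>1$ such that $\Theta$ is defined for $(x,\tau)$ near
$\{\rho_{j-1}\le s'\}\times\{|\tau|\le r\}$. Put
$$\Omega=\{\rho_j<s'\},\qquad \Omega_0=\Omega\cap\{w\notin\overline{D''}\},\qquad
\Omega_1=\Omega\cap\{w\in D'\}.$$
On $\Omega_0$ we have $\rho_j=\rho_{j-1}$, so $\Theta$ is defined there.

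Let $\vartheta(w)$ be a cut-off function supported in $D'$ and equal to $1$ near
$\overline{D''}$. Let $\mathcal H$ be the operator of (F5) on $\Omega$. For a bounded
holomorphic function $\beta$ on $\Omega_0\cap\Omega_1$ put
$$\mathcal P_0\beta=\vartheta\beta-\mathcal H(\beta\,\dbar\vartheta),\qquad
\mathcal P_1\beta=(\vartheta-1)\beta-\mathcal H(\beta\,\dbar\vartheta),$$
with the products extended by zero. Each $\mathcal P_i$ is a bounded linear operator into
$H^\infty(\Omega_i)$, and $\mathcal P_0\beta-\mathcal P_1\beta=\beta$. Both operators
preserve holomorphic dependence on $\tau$.

The compact set
$$C=\{\rho_{j-1}\le s',\ w\in\overline{D'}\}\times\{|\tau|\le r\}\times\{|u|\le1\}$$
is holomorphically convex in the convex domain $(X'\cap\{w\in D\})\times\C^{1+N}$, hence
polynomially convex. The homotopy $\Theta(x,t\tau,tu)$ joins $g(x)$ to $\Theta$ and is
constant on $\Lambda=\{\tau=0,\,u=0\}$. For any $\delta>0$, Lemma \ref{local} gives a
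section $\Theta_1$ near $\overline{\Omega_1}\times\{|\tau|\le r\}\times\{|u|\le1\}$
such that on $C$
$$\Theta_1(x,\tau,u)=\Theta\bigl(x,\tau,u+\eta(x,\tau,u)\bigr),\qquad
|\eta|\le\delta,\qquad \eta(x,0,0)=0 .$$
Consider the equation
\begin{equation}\label{glue}
\beta=\tau^{-1}\eta(x,\tau,\tau\mathcal P_1\beta)
\end{equation}
for a bounded holomorphic map $\beta:(\Omega_0\cap\Omega_1)\times\{|\tau|<r\}\to\C^N$.
Take $\delta$ so small that $r\delta\|\mathcal P_i\|<1/2$ for $i=0,1$. By the Schwarz
lemma, the right side of (\ref{glue}) maps the ball $\|\beta\|\le\delta$ into itself. By
the Cauchy estimates, its Lipschitz constant is at most $2\delta\|\mathcal P_1\|<1$.
So (\ref{glue}) has a solution, and the sections
$$\Theta(x,\tau,\tau\mathcal P_0\beta)\quad(x\in\Omega_0),\qquad
\Theta_1(x,\tau,\tau\mathcal P_1\beta)\quad(x\in\Omega_1)$$
agree on the overlap. Together they form a section on $\Omega\times\{|\tau|<r\}$ that
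equals $g$ at $\tau=0$. On $\{\rho_{j-1}\le s\}\times\{|\tau|\le1\}$ its coordinate in
the tube $\Theta$ is $O(\delta)$, as required. \fin

\paragraph{Step 4. Sections over an annulus.}
Fix a finite $R$ and a real $a$, and let $\gamma=\{\re w=a,\ |\im w|\le R\}$. A
\emph{piece with cut $a$} is a holomorphic map $y$ to $\CP^N$, defined near the
rectangle $\{a\le\re w\le a+1,\ |\im w|\le R\}$, such that for $w$ near $\gamma$ the map
$\Phi$ is biholomorphic at $(w,y(w))$ and (\ref{bfe}) holds. A piece defines a section
$$y^a(w)=\kappa(w,y(w)),\qquad a\le\re w\le a+1,$$
near $K_R$. This section does not change when $a$ is moved slightly.

\begin{lemma}\label{pieces}{\rm
(i) If $F$ is regular on $\gamma\times\{b\}$ for some $b\in\C^N$, then a piece with cut
$a$ exists.

(ii) For any two pieces $y_0,y_1$ with cut $a$, the sections $y_0^a,y_1^a$ are homotopic
near $K_R$.
}\end{lemma}

\noindent Proof. For small $\varepsilon>0$ consider the rectangles
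$$V=\{|\re w-a|<\varepsilon\}\cap S_{R+\varepsilon},\qquad
\Pi=\{-\varepsilon<\re w-a<1+\varepsilon\}\cap S_{R+\varepsilon}.$$
Let $u$ be a holomorphic map to $\C^N$ near $\overline V$ such that $F$ is regular along
its graph. We claim:

\medskip\noindent
$(*)$ \emph{There are pieces in $H^\infty(\Pi)^N$ arbitrarily close to $u$ on $V$. Any two
that are sufficiently close to $u$ on $V$ are joined by a path of pieces in $H^\infty(\Pi)^N$.}
\medskip

Put $A(w)=F_y(w,u(w))$. We first construct a bounded right inverse $\mathcal R$ of the operator
$$H^\infty(\Pi)^N\to H^\infty(V)^N,\qquad \xi\mapsto\xi(w+1)-A(w)\xi(w).$$
The matrix $A$ defines a vector bundle on an annulus, which is trivial by (F2). So there is
an invertible holomorphic matrix $\Psi$ near $\overline\Pi$ with $\Psi(w+1)=A(w)\Psi(w)$
near $\overline V$. The substitution $\xi=\Psi\zeta$ reduces us to
$\zeta(w+1)-\zeta(w)=\beta(w)$. Let $\theta$ be a smooth function of $\re w$, equal to $0$
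near the left edge of $V$ and to $1$ near the right edge. Let $\zeta_0$ be
$(\theta-1)\beta$ on $V$, $(\theta\beta)(w-1)$ on $V+1$, and $0$ in between. It solves the
difference equation, and $\dbar\zeta_0$ descends to a bounded form on the annulus.
Subtracting the Cauchy--Green transform of this form gives $\mathcal R$.

Now let $\mathcal N(v)=v(w+1)-F(w,v(w))$, $w\in V$. Then
$$\mathcal N(v+\mathcal R\beta)=\mathcal N(v)+\beta-
\bigl[F(w,v+\mathcal R\beta)-F(w,v)-A\,\mathcal R\beta\bigr].$$
If $\|v-u\|_V$ and $\|\beta\|$ are small, the bracket has Lipschitz constant at most $1/2$
in $\beta$. Hence, whenever $\|v-u\|_V$ and $\|\mathcal N(v)\|$ are small, the equation
$\mathcal N(v+\mathcal R\beta)=0$ has a solution $\beta(v)$, continuous in $v$, with
$\|\beta(v)\|\le2\|\mathcal N(v)\|$. No bound for $v$ on the rest of $\Pi$ is needed.
For the first part of $(*)$, use Runge's theorem to choose a polynomial $v$ close to $u$ on
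$\overline V$ and to $F(w-1,u(w-1))$ on $\overline V+1$. For the second part, let $v$ run
along the segment joining the two pieces; the correction vanishes at its ends. This proves
$(*)$. Taking $u\equiv b$ proves (i).

For (ii) we first remove the poles. On an open rectangle containing the closed one, lift
$y_0,y_1$ to nowhere vanishing holomorphic vectors in $\C^{N+1}$. By (F2), an invertible
holomorphic matrix takes them to $(0,\dots,0,1)$ and $(\mu_1,\dots,\mu_N,\mu)$. The
function $\mu$ is nonzero at the common zeros of the $\mu_j$. By interpolating
$\log\mu$ at these zeros we find holomorphic $k_j$ such that $\mu+\sum k_j\mu_j$ has no
zeros. (If all $\mu_j\equiv0$, take $k_j=0$.) Thus a projective transformation depending
holomorphically on $w$ makes both $y_0$ and $y_1$ take values in $\C^N$. It replaces $F$
by a map that is birational over the meromorphic functions near $\gamma$. The proof of
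$(*)$ applies to this map. Let $\{q\neq0\}$ be its set of regular points.

The polynomial $p(w,\lambda)=q(w,y_0+\lambda(y_1-y_0))$ is nonzero at $\lambda=0,1$ for
$w\in\gamma$. Move $a$ slightly so that its degree and its number of distinct roots are
constant along $\gamma$. The roots then move without meeting each other or the points
$0,1$. By isotopy extension there are paths $t\mapsto\lambda(w,t)$ from $0$ to $1$ that
avoid the roots and depend continuously on $w\in\gamma$. By the Weierstrass theorem we may
take $\lambda$ to be a polynomial in $(w,t)$, keeping its values at $t=0,1$. For small
$\varepsilon$, claim $(*)$ applies to each of the maps
$$u_t=y_0+\lambda(w,t)(y_1-y_0),\qquad 0\le t\le1 .$$
It assigns to $t$ one homotopy class, that of the pieces close to $u_t$ on $V$, and shows
that this class is locally constant in $t$. Since $u_0=y_0$ and $u_1=y_1$, (ii) follows. \fin

\paragraph{Step 5. A universal section.}
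Choose $b\in\C^N$ such that $F$ is regular at $(w,b)$ for $w$ outside a discrete set, and a
line $\re w=a_0$ missing that set. For each $R$, Lemma \ref{pieces}(i) gives a piece $y_R$
with cut $a_0$. Call a section near $K_R$, or near a block over $K_R$, \emph{standard} if it
is homotopic there to $y_R^{a_0}$, regarded as independent of $c$. By Lemma
\ref{pieces}(ii), a standard section remains standard on any smaller block.

Let $y$ be a nonsingular solution in $S_{R'}$, where $R'>R$. For suitable $a$ arbitrarily
close to $a_0$, it is a piece with cut $a$, and $y_R^a=y_R^{a_0}$. By Lemma
\ref{pieces}(ii), the section $y^a$ near $K_R$ is standard.

There is a sequence of tubes $T_j$ around standard sections near annuli $K_{R_j}$ with the
following property. For rational $R$, every standard section $\varphi$ near $K_R$ satisfies
\begin{equation}\label{cover}
\varphi(w)=T_j(w,v(w)),\qquad |v|<1/4\ \mbox{ on }K_R,
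\end{equation}
for some $j$ with $R_j=R$. To see this, take a tube around each $\varphi$. Its part
$|u|<1/4$ contains a neighbourhood of $\varphi(K_R)$ that is a finite union of sets from a
fixed countable base of $Z$. There are countably many such unions. For each rational $R$,
keep one tube for each union that occurs.

We construct a section $f$ on all of $X_N$ and points $c_j\in\C^N$ such that
\begin{equation}\label{univ}
f(w,c_j+u)=T_j\bigl(w,u+\eta_j(w,u)\bigr),\qquad |\eta_j|<1/8
\qquad(w\in K_{R_j},\ |u|\le1).
\end{equation}
Start with a block $B_0$, a standard section $f_0$ near it, and a tube $\Theta_0$ around
$f_0$. Given $B_{j-1}$, $f_{j-1}$ and $\Theta_{j-1}$, choose $c_j$ so that the ball
$|c-c_j|\le1$ is disjoint from the ball of $B_{j-1}$. Put
$E_j=K_{R_j}\times\{|c-c_j|\le1\}$. Both blocks are holomorphically convex, and a linear
function of $c$ maps them into disjoint discs. Hence $B_{j-1}\cup E_j$ is holomorphically
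convex. Choose a block $B_j$ containing this union in its interior, in such a way that the
blocks $B_j$ exhaust $X_N$.

The sections $f_{j-1}$ near $B_{j-1}$ and $T_j(w,c-c_j)$ near $E_j$ are both standard. So
Lemma \ref{global} gives a standard section $f_j$ near $B_j$ approximating both. We require
that $f_j$ satisfy (\ref{univ}) for this $j$, and that over $B_{j-1}$ it lie in the part
$|u|<1$ of $\Theta_{j-1}$. Choose a tube $\Theta_j$ around $f_j$, and let $W_j$ be its part
$|u|\le1$ over $B_j$. By rescaling $u$ we make it so thin that
\begin{itemize}
\item $W_j\subset W_{j-1}$ over $B_{j-1}$;
\item for $i<j$, the fibres of $W_j$ over $B_i$ have diameter less than $2^{-j}$ in the
coordinates of $\Theta_i$;
\item every section with graph in $W_j$ satisfies (\ref{univ}) for this $j$.
\end{itemize}
Over each point of $X_N$, the fibres of the $W_j$ are eventually nested compact sets in a
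Hausdorff space, and they shrink to a single point. These points define $f$. On $B_i$ it is
the uniform limit of the $f_j$ in the coordinates of $\Theta_i$. So $f$ is holomorphic, and
it satisfies (\ref{univ}) for all $j$.

By the Cauchy estimates, $\|\partial\eta_j/\partial u\|\le1/4$ for $|u|\le1/2$. In
particular, $f:X_N\to Z$ is locally biholomorphic on a nonempty open set.

\paragraph{Step 6. The map $Y$.}
Regard $f$ as a map on $\C\times\C^N$, periodic in $w$, and put
$$\Sigma=\{(w,c):\ f(w,c)\notin\kappa(\{w\}\times\C^N)\}.$$
By Step 1, $\Sigma$ is locally the preimage of a hypersurface, so it is analytic. It is a
proper subset because $f$ is somewhere locally biholomorphic. Off $\Sigma$, define the
holomorphic map $Y$ by
$$\kappa(w,Y(w,c))=f(w,c).$$
Its Jacobian in $c$ is not identically zero. Near a point of $\Sigma$ the map $f$ takes
values in some other chart. There each component of $Y$ equals $P(f)/Q(f)$, where $P/Q$ is a
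component of the transition map and $Q(f)\ne0$ off $\Sigma$. Thus $Y$ is meromorphic on
$\C\times\C^N$.

If neither $(w,c)$ nor $(w+1,c)$ lies in $\Sigma$, then
$\kappa(w,Y(w,c))=\kappa(w+1,Y(w+1,c))$. By the definition of $\sim$, this says that $F$ is
regular at $(w,Y(w,c))$ and that $Y(w+1,c)=F(w,Y(w,c))$. For $I$ as in (a), this applies with
$c=I(w)$ for all $w$ outside a discrete set. This proves the equation for $Y$ and statement (a).

For (b), enlarge $R$ slightly to make it rational. By Step 5 the solution $y$ gives a
standard section $y^a$ near $K_R$. Write it in the form (\ref{cover}). For $w\in K_R$, the
map $u\mapsto v(w)-\eta_j(w,u)$ is a contraction of the ball $|u|\le1/2$. Its fixed point
$u(w)$ is holomorphic in the interior of $K_R$. Hence $I(w)=c_j+u(w)$ is periodic and
holomorphic in $S_R$, and $f(w,I(w))=y^a(w)$ by (\ref{univ}). If $a<\re w<a+1$ and $y(w)$ is
finite, it follows that $(w,I(w))\notin\Sigma$ and $Y(w,I(w))=y(w)$. By the identity theorem,
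(\ref{gs}) holds throughout $S_R$. Theorem \ref{main} is proved. \fin

\begin{cor}{\rm
Every BFE (\ref{bfe}) has an $N$-parameter family of nonsingular solutions meromorphic in
$\C$. If $y$ is a nonsingular solution in $S_{R'}$ and $R<R'$, then some sequence of
solutions meromorphic in $\C$ converges to $y$ locally uniformly in $S_R$ outside a discrete set.
}\end{cor}

\noindent Proof. For the first statement take $I$ constant. For the second, replace the map
$I$ from (b) by the partial sums of its Fourier series, which are entire. \fin

The general solution in \cite{Re} is rational in the periodic functions. This is impossible
once the degrees of the iterates $F^k$ are unbounded.

\begin{theor}\label{deg}{\rm
Let $F$ have constant coefficients. Suppose that $Y(w+1,c)=F(Y(w,c))$, where $Y$ is a
rational map of degree $d$ in $c$ with coefficients in $\M$ and
$\det(\partial Y/\partial c)\not\equiv0$. Then $\deg F^k\le d^N$ for all $k\ge1$.
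}\end{theor}

\noindent Proof. For $w$ outside a countable set, all the maps $Y_k=Y(w+k,\cdot)$ are dominant
rational maps of degree at most $d$, and $F^k\circ Y_0=Y_k$. A generic line $\ell$ contains
exactly $\deg F^k$ points that $F^k$ sends into a generic hyperplane $H$. By genericity, each
of them has a preimage $c$ under $Y_0$ at which $Y_0$ is locally biholomorphic and $Y_k$ is
holomorphic. These preimages are distinct isolated solutions of the conditions
$Y_0(c)\in\ell$, $Y_k(c)\in H$. The conditions are $N$ equations of degree at most $d$, so
B\'ezout's theorem gives the bound. \fin

\begin{rem}{\rm
Birationality cannot be dropped from Theorem \ref{main}. The equation
$$y(w+1)=\frac{y(w)^2}{\Gamma\bigl((w+1)/2\bigr)}$$
has no nonzero meromorphic solution near the real axis. Indeed, let $n_k$ be the order of
such a solution at $w=k$. Then $n_{-2m}=1+4n_{-2m-2}$ for $m\ge0$. Hence
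$3n_0+1=4^m(3n_{-2m}+1)$ for all $m$, which forces $3n_0+1=0$, an impossibility.
}\end{rem}

\begin{rem}{\rm
Unlike the formula of \cite{Re}, the map $Y$ is obtained by a limiting process, and we have
no estimate of its growth. The periodic map $I$ in (b) need not be unique and may depend on
$R$. We do not claim that one $I$ serves in the whole plane.
}\end{rem}

\section{Acknowledgements}

The proof uses several ideas of other authors. Cantat and de Cornulier \cite{CC} glue
birational models into a non-separated space on which birational maps act. Lemmas \ref{spray}
and \ref{local} adapt Gromov's localization of sprays and his homotopy Runge theorem
\cite{Gr}. Tubes, small bumps and gluing by a contraction are standard tools of Oka theory;
see \cite{Fo} and, for a form close to ours, \cite{ADGWX}. Placing copies of a countable
family of maps on distant balls goes back to G.\,D.~Birkhoff's universal entire function and
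was developed for Oka manifolds by Kusakabe \cite{Ku}.

\begin{thebibliography}{99}
\bibitem{ADGWX} S.~An, Y.-H.~Du, B.~Guo, P.-C.~Wang, S.-Y.~Xie, A local approximation
characterization of Oka manifolds, arXiv:2610.10475.
\bibitem{CC} S.~Cantat, Y.~de Cornulier, Commensurating actions of birational groups and
groups of pseudo-automorphisms, J. \'Ec. polytech. Math. 6 (2019).
\bibitem{DF} J.~Diller, C.~Favre, Dynamics of bimeromorphic maps of surfaces, Amer. J. Math.
123 (2001).
\bibitem{Fo} F.~Forstneri\v c, \emph{Stein Manifolds and Holomorphic Mappings}, 2nd ed.,
Springer, 2017.
\bibitem{Gr} M.~Gromov, Oka's principle for holomorphic sections of elliptic bundles,
J. Amer. Math. Soc. 2 (1989).
\bibitem{HKLM} R.~Halburd, R.~Korhonen, Y.~Liu, T.~Meng, On the extension of analytic
solutions of first-order difference equations, arXiv:2502.03955.
\bibitem{Ho} L.~H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables},
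3rd ed., North-Holland, 1990.
\bibitem{Ke} N.~Kerzman, H\"older and $L^p$ estimates for solutions of $\dbar u=f$ in strongly
pseudoconvex domains, Comm. Pure Appl. Math. 24 (1971).
\bibitem{Ku} Y.~Kusakabe, Dense holomorphic curves in spaces of holomorphic maps and
applications to universal maps, arXiv:1702.08022.
\bibitem{Pr} C.~Praagman, Fundamental solutions for meromorphic linear difference equations in
the complex plane, and related problems, J. Reine Angew. Math. 369 (1986).
\bibitem{Re} K.\,V.~Rerikh, General solution of functional equations defined by generic
linear-fractional mappings $F_1:\C^N\to\C^N$ and by generic maps birationally equivalent to
$F_1$, arXiv:0812.1371.
\bibitem{Sh1} S.~Shimomura, Entire solutions of a polynomial difference equation, J. Fac. Sci.
Univ. Tokyo Sect. IA Math. 28 (1981).
\bibitem{Sh2} S.~Shimomura, Meromorphic solutions of difference Painlev\'e equations,
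J. Phys. A 42 (2009).
\bibitem{Si} Y.-T.~Siu, Every Stein subvariety admits a Stein neighborhood, Invent. Math. 38
(1976).
\bibitem{Ya} N.~Yanagihara, Meromorphic solutions of some difference equations, Funkcial.
Ekvac. 23 (1980).
\end{thebibliography}

\end{document}
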